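\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bbm,geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\Lt}{\otimes^{\mathbb{L}}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
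\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\BAR}{Bar}

\title[Optimal uniform twisted homological stability]
{Optimal uniform twisted homological stability for mapping class groups
and braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the mapping class groups of genus $g$ surfaces with one boundary
component satisfy homological stability in the range $d<g/3$, with
coefficients in any irreducible algebraic representation of the symplectic
group. For the braid groups on $2g+1$ strands, acting through the integral
Burau representation, the range is $d<g/2$. Both ranges are optimal, and they
confirm predictions of Miller, Patzt, Petersen and Randal-Williams. The proof
applies Hepworth's complex of injective words for algebras to the duals of the
coordinate rings of symplectic groups.
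\end{abstract}

\maketitle

\section{Introduction}

\subsection{Uniform twisted homological stability}

Suppose given groups $\Gamma_1\to\Gamma_2\to\cdots$, a $\Gamma_n$-module $V_n$
for each $n$, and equivariant maps $V_{n-1}\to V_n$.
\emph{Twisted homological stability} asserts that the relative groups
\[
  H_d(\Gamma_n,\Gamma_{n-1};V_n,V_{n-1})
\]
vanish in a range of degrees that grows with $n$. This is known for many
families of groups when the coefficients are polynomial~\cite{RWW}, but the
range shrinks as the polynomial degree increases.

Miller, Patzt, Petersen and Randal-Williams~\cite{MPPRW} discovered that for
irreducible representations of classical groups there is often a
\emph{uniform} range, independent of the representation. Uniform ranges are
needed whenever one must control many representations of a single group at
once. This happens for moments of $L$-functions over function
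fields~\cite{BDPW}, and for relative completions of mapping class
groups~\cite{Hain}. The stable homology imposes an upper bound on the slope of
any uniform range, and it is predicted in \cite[section~1.6]{MPPRW} that the
bound is attained. We prove this for mapping class groups and for braid groups.

\subsection{The groups and their coefficients}\label{subsection-coefficients}

We work over $\bbC$. All the coefficient systems are defined over $\mathbb{Q}$,
so the results hold over any field of characteristic zero.

Let $P$ be a finite-dimensional vector space with an alternating form, and let
$\lambda$ be a partition with $l(\lambda)$ parts. We write $V_\lambda(P)$ for
the subspace of the Schur functor $\bS_\lambda(P)\subseteq P^{\otimes|\lambda|}$
on which all contractions with the form vanish. Let $P_n$ be the space with
basis $\alpha_1,\ldots,\alpha_{n-1}$ and form
\[
  \pair{\alpha_i}{\alpha_{i+1}}=1,\qquad
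  \pair{\alpha_i}{\alpha_j}=0\quad\text{for }|i-j|>1,
\]
and put $V_\lambda(r)=V_\lambda(P_{r+1})$, so that
$V_\lambda(r)\subseteq V_\lambda(r+1)$. Then $V_\lambda(2g)$ is the irreducible
representation of $\Sp_{2g}$ with highest weight $\lambda$ if
$l(\lambda)\leqslant g$, and it is zero otherwise.

The mapping class group $\Mod_g^1$ of a genus $g$ surface with one boundary
component acts on the first homology of the surface, which we identify with
$P_{2g+1}$. So it acts on $V_\lambda(2g)$. The braid group $B_n$ acts on $P_n$,
and so on $V_\lambda(n-1)$, by the \emph{integral Burau representation}
\begin{equation}\label{equation-burau}
  \sigma_i(x)=x+\pair{\alpha_i}{x}\alpha_i .
\end{equation}

\subsection{The optimal ranges}

Our main results are the following.

\begin{theorem}\label{theorem-mcg}
The group
\[
  H_d\big(\Mod_g^1,\Mod_{g-1}^1;V_\lambda(2g),V_\lambda(2g-2)\big)
\]
vanishes for $3d<2g-\max(1,l(\lambda))$. In particular it vanishes for
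$d<g/3$, for every $\lambda$.
\end{theorem}

\begin{theorem}\label{theorem-braid}
\leavevmode
\begin{enumerate}
\item The group $H_d(B_{2g+1},B_{2g-1};V_\lambda(2g),V_\lambda(2g-2))$ vanishes
for $2d<2g-\max(1,l(\lambda))$. In particular it vanishes for $d<g/2$, for
every $\lambda$.
\item The group $H_d(B_n,B_{n-1};V_\lambda(n-1),V_\lambda(n-2))$ vanishes for
$2d\leqslant n-l(\lambda)-4$. In particular it vanishes for
$d\leqslant n/4-2$, for every $\lambda$.
\end{enumerate}
\end{theorem}

The inequality $d<g/3$ cannot be weakened to $d\leqslant g/3$. As observed in
\cite[section~1.6]{MPPRW}, for $\lambda=(1^{3k})$ the stable homology, computed
by Looijenga~\cite{Looijenga}, is nonzero in degree $k$. These coefficients
vanish for $g<3k$, and the relative groups in degree $k$ vanish for $g>3k$, so
the relative group with $(g,d)=(3k,k)$ is nonzero. In the same way the
partition $(k+1,2^k,1^{k-1})$, which has length $2k$ and nonzero stable braid
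homology in degree $k$ \cite[Remark~7.0.15]{BDPW}, shows that $d<g/2$ cannot be
weakened to $d\leqslant g/2$.

\subsection{Comparison with work of Miller-Patzt-Petersen-Randal-Williams}

The best previous uniform ranges that we know of are those of~\cite{MPPRW}.
Their Theorem~1.1 gives the vanishing in Theorem~\ref{theorem-mcg} for
$4d<2g-l(\lambda)$, which is a uniform slope of $\frac14$ where we obtain
$\frac13$. Their Theorem~1.4 gives the vanishing in
Theorem~\ref{theorem-braid}(2) for $17d<n-\max(2,l(\lambda))$, which is a
uniform slope of $\frac1{34}$ where we obtain $\frac14$. For nonempty
$\lambda$, Theorem~\ref{theorem-mcg} also improves on the non-uniform range
$3d<2g-2|\lambda|$ of Galatius, Kupers and Randal-Williams
\cite[Example~5.22]{GKRW}.

There is a third prediction in \cite[section~1.6]{MPPRW}, of slope $\frac13$
for automorphism groups of free groups. We do not prove it.

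\subsection{Discussion: Two consequences}

Starting in a genus where the coefficients are zero and applying the theorems
repeatedly, we obtain vanishing results that hold in \emph{every} genus:
\begin{align*}
  H_d(\Mod_g^1;V_\lambda(2g))&=0\quad\text{for }d<l(\lambda)/3,\\
  H_d(B_{2g+1};V_\lambda(2g))&=0\quad\text{for }d<l(\lambda)/2.
\end{align*}

Theorem~\ref{theorem-braid}(2) also shows that $\theta(n)=(n-11)/4$ is a
uniform stability bound in the sense of \cite[Definition~11.3.16]{BDPW}. By
\cite[Theorem~11.3.19]{BDPW}, the asymptotic formula for the $r$-th moment of
quadratic $L$-functions over $\mathbb{F}_q(t)$ stated in
\cite[section~1.2]{MPPRW} then holds with error
$O(4^{g(r+1)}q^{-(g-5)/4})$.

\subsection{Method of proof}

Hepworth~\cite{Hepworth} showed that the methods of homological stability apply
to algebras that are not group algebras. Homology is replaced by $\Tor$, and
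the complex of injective words is replaced by a complex of induced modules
whose faces are written in braid generators. He proves that this complex is
highly acyclic for Iwahori-Hecke algebras by filtering it until a cone appears.
We use the same idea for different algebras, in order to answer a question
about groups.

Our overall strategy, of transferring stability from a second family along a
representation, is that of~\cite{MPPRW}. There the second family consists of
arithmetic groups, and one needs Borel's vanishing theorem together with the
connectivity of complexes defined over $\mathbb{Z}$. We take instead the
algebras $\cO(G)^*$, where $G$ is a Zariski closure. Hepworth's complex is then
dual to a complex of functions on varieties of frames, which are analogues of
the algebraic arc complexes of Sierra and Wahl~\cite{SW}. Filtering by
polynomial degree turns the frames into isotropic tuples, and the zero vector
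becomes a cone point. For an even number of strands this falls one degree
short. We gain that degree by a calculation on a Heisenberg group, suggested by
the middle operator of Rumin's complex~\cite{Rumin}.

The transfer argument uses the acyclicity repeatedly, so a constant loss at each
step would damage the slope. To avoid this, we take the complement of $m$
strands in $B_n$ to be a group of braids in an annulus, and not just $B_{n-m}$.
The step from $m$ to $n$ strands then gains
$\lfloor n/2\rfloor-\lfloor m/2\rfloor$ degrees, and these gains telescope.

The topological inputs are the connectivity theorems for arc complexes of
Hatcher and Wahl~\cite{HW} and of Harr, Vistrup and Wahl~\cite{HVW}.

\subsection{Outline of the paper}
\begin{itemize}
\item Sections~\ref{section-background} and~\ref{section-braids} give background
on algebraic groups and on annular braids.
\item Section~\ref{section-complex} defines the complex $\cD(\Gamma,n)$ and
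states our acyclicity theorem.
\item Sections~\ref{section-frames} and~\ref{section-filtration} prove that
theorem.
\item Sections~\ref{section-ss} and~\ref{section-comparison} use it to transfer
stability from algebraic groups to discrete ones.
\item Section~\ref{section-rational} computes the homology of the algebraic
groups.
\item Section~\ref{section-proof} proves Theorems~\ref{theorem-mcg}
and~\ref{theorem-braid}.
\end{itemize}

\section{Background on algebraic groups and alternating forms}
\label{section-background}

This section collects the algebraic facts that we need. Throughout the paper a
chain complex is called \emph{$c$-connective} if its homology vanishes in
degrees less than $c$, and $\one$ denotes the trivial module of an augmented
algebra.

\subsection{The algebra of an algebraic group}

Let $G$ be a connected linear algebraic group. The full linear dual
$A(G)=\cO(G)^*$ is an augmented algebra under convolution, and we give it no
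topology. It is functorial in $G$, it contains the group algebra $\bbC G$, and
it acts on every rational $G$-module. Commuting subgroups give commuting
subalgebras. We use inversion in $G$ to pass between left and right modules.
We write $H^j(G,-)$ for rational cohomology~\cite{Jantzen}.

\begin{lemma}\label{lemma-tor}
For any rational $G$-module $N$ there is a natural isomorphism
$\Tor_j^{A(G)}(N^*,\one)\cong H^j(G,N)^*$. In particular, if $G$ is a closed
subgroup of $G'$ then
\[
  \Tor_j^{A(G)}(A(G'),\one)\cong H^j(G'/G,\cO)^*.
\]
\end{lemma}

\begin{proof}
Let $L$ be a Levi subgroup, so that $G/L$ is an affine space. Its algebraic de
Rham complex $I^\bullet$ is a resolution of the trivial module. Since $L$ is
reductive, each $I^j$ is a summand of a finite sum of copies of $\cO(G)$. So
$I^\bullet$ is an injective resolution, and its dual is a projective resolution
of $\one$ over $A(G)$. The natural map
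$N^*\otimes_{A(G)}I^*\to((N\otimes I)^G)^*$ is an isomorphism for $I=\cO(G)$,
and hence for each $I^j$. The second statement is the case $N=\cO(G')$, by
\cite[I.4.10 and~I.5.12]{Jantzen}.
\end{proof}

For a finite-dimensional rational module $V$ we put
$H_j(G;V)=\Tor_j^{A(G)}(V,\one)$. This is dual to $H^j(G,V^*)$.

We will compute the cohomology of homogeneous spaces using the following
standard consequence of the vanishing of local cohomology below the depth.

\begin{lemma}\label{lemma-depth}
Let $X$ be an affine Cohen-Macaulay scheme of finite type, and let $X^\circ$ be
an open subscheme whose complement has codimension at least $k\geqslant2$. Then
$\cO(X^\circ)=\cO(X)$, and $H^j(X^\circ,\cO)=0$ for $0<j\leqslant k-2$.
\end{lemma}

\subsection{Alternating forms}

For a subspace $P$ of a symplectic space $F$, put
\[
  G(P)=\{g\in\Sp(F)\mid (g-1)F\subseteq P\}.
\]
This is the pointwise stabiliser of $P^\perp$. It is an extension of a
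symplectic group by a unipotent group, so it is connected, and its Lie algebra
is $\Sym^2P\subseteq\Sym^2F=\mathfrak{sp}(F)$. It is unchanged when $F$ is
enlarged. If $P$ and $P'$ are orthogonal then $G(P)$ and $G(P')$ commute.

For a vector space $L$, let $N(L,P)\subseteq\Hom(L,P)$ be the scheme of linear
maps that pull the form back to zero. Thus $N_r(P)=N(\bbC^r,P)\subseteq P^r$ is
cut out by the quadrics $\pair{x_i}{x_j}$ for $i<j$. Let $Y_r(P)\subseteq P^r$
be the scheme defined by $\pair{x_i}{x_j}=1$ for $i<j$. We filter $\cO(Y_r(P))$
by polynomial degree. The next lemma is well known; compare~\cite{SSW}.

\begin{lemma}\label{lemma-null}
\leavevmode
\begin{enumerate}
\item There is an isomorphism
$\cO(N(L,P))\cong\bigoplus_\lambda V_\lambda(P)^*\otimes\bS_\lambda(L)$,
natural in $L$ and $P$.
\item If the form on $P$ has rank $2h$, and $r\leqslant h+1$, then the quadrics
defining $N_r(P)$ form a regular sequence, and $\gr\cO(Y_r(P))=\cO(N_r(P))$.
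\end{enumerate}
\end{lemma}

\begin{proof}
The degree $k$ part of $\cO(\Hom(L,P))$ is the space of coinvariants of the
symmetric group on $(P^*)^{\otimes k}\otimes L^{\otimes k}$. Passing to
$N(L,P)$ divides the first factor by all insertions of the form, and the
quotient is dual to the common kernel of the contractions. This proves~(1).

For (2) we may assume that $P$ is symplectic. The isotropic $r$-tuples that span
a space of dimension $j\leqslant\min(h,r)$ form a variety of dimension
$jr+j(2h-j)-\binom j2$. This is equal to
\[
  2hr-\tbinom r2-\tfrac12(r-j)(4h+1-r-3j),
\]
and so is at most $2hr-\binom r2$. Hence the quadrics form a regular sequence.
They are the leading terms of the equations of $Y_r(P)$, so they generate the
ideal of all leading terms.
\end{proof}

\section{Braids, surfaces and annular complements}\label{section-braids}

We now introduce the algebraic groups that we will use, together with Zariski
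dense groups of braids inside them.

The space $P_n$ is symplectic when $n$ is odd. When $n$ is even its radical is
spanned by
\[
  v_n=\alpha_1+\alpha_3+\cdots+\alpha_{n-1},
\]
and $\pair{v_n}{\alpha_n}=1$. We regard all of our spaces as subspaces of $P_N$
for some large odd $N$.

\begin{definition}[The algebras $A_{m,n}$]
For $1\leqslant m<n$ put $P_{m,n}=P_n\cap P_m^\perp$, and put $P_{n,n}=0$.
Define
\[
  G_{m,n}=G(P_{m,n}),\qquad A_{m,n}=A(G_{m,n}).
\]
Since $P_{1,n}=P_n$, we write $G_n=G_{1,n}$ and $A_n=A_{1,n}$. For $m<n$ we also
put
\[
  \delta(m,n)=\lfloor n/2\rfloor-\lfloor m/2\rfloor,\qquad
  \epsilon(m,n)=\max(1,\delta(m,n)).
\]
\end{definition}

For $a\leqslant m\leqslant n$, the group $G_{a,n}$ contains $G_{a,m}$ and
$G_{m,n}$, and $G_{m,n}$ commutes with $G_m$.

\begin{lemma}\label{lemma-P}
Let $m<n$. Put $\beta=v_{m+1}$ if $m$ is odd and $\beta=v_m$ if $m$ is even.
Then $P_{m,n}$ has basis $\beta,\alpha_{m+1},\ldots,\alpha_{n-1}$. Its radical is
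spanned by the $v_k$ for even $k\in\{m,n\}$. If $n$ is odd then its form has
rank $2\delta(m,n)$.
\end{lemma}

\begin{proof}
The radical of $P_n$ meets $P_m$ trivially, so $\dim P_{m,n}=n-m$. The listed
vectors are independent and lie in $P_{m,n}$. The orthogonal of $P_{m,n}$ in
$P_n$ is the sum of $P_m$ and the radical of $P_n$, and the remaining claims
follow.
\end{proof}

Let $D_1\subset D_2\subset\cdots$ be nested discs, with $n$ marked points in
$D_n$, so that $B_n$ is the mapping class group of $D_n$. Let $\Sigma_n$ be the
double cover of $D_n$ branched at the marked points, and let $\Mod(\Sigma_n)$ be
its mapping class group relative to the boundary. Then $H_1(\Sigma_n)=P_n$ and
$\Mod(\Sigma_{2g+1})=\Mod_g^1$. The maps $\Mod(\Sigma_m)\to\Mod(\Sigma_n)$ are
injective, and $\Sigma_{2g-1}\subset\Sigma_{2g+1}$ induces the usual
stabilisation. A mapping class supported in $\Sigma_n$ changes each homology
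class of $\Sigma_N$ by an element of $P_n$. So lifting braids and acting on
homology gives homomorphisms
\[
  B_n\longrightarrow\Mod(\Sigma_n)\longrightarrow G_n,
\]
whose composite is given by~\eqref{equation-burau}. The full twist
$\Delta_k^2\in B_k$ acts as the square of the transvection along $v_k$ when $k$
is even. When $k$ is odd it acts as $-1$ on $P_k$ and as $+1$ on $P_k^\perp$.
See \cite[sections~4.4 and~9.4]{FM}.

\begin{definition}[The groups $C_{m,n}$]
For $1\leqslant m\leqslant n$, let $\widetilde C_{m,n}\subseteq B_n$ be the braid
group of the $n-m$ marked points in the annulus $D_n\setminus D_m$. Let
$C_{m,n}$ be the subgroup of braids whose total winding number about $D_m$ is
even. Both groups are trivial when $m=n$.
\end{definition}

For $m<n$ the group $\widetilde C_{m,n}$ is generated by
$\sigma_{m+1},\ldots,\sigma_{n-1}$, which have winding number $0$, and by
$J=\Delta_{m+1}^2\Delta_m^{-2}$, which has winding number $1$. The lift of $J$
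acts on $\Sigma_m$ as the deck involution. So elements of $C_{m,n}$ lift to maps
that are the identity on $\Sigma_m$. It follows that $C_{m,n}$ commutes with
$\Mod(\Sigma_m)$ as well as with $B_m$, and that it maps into $G_{m,n}$. Note
also that $C_{a,n}$ contains $C_{a,m}$ and $C_{m,n}$ for
$a\leqslant m\leqslant n$.

\begin{lemma}\label{lemma-dense}
The image of $C_{m,n}$ is Zariski dense in $G_{m,n}$.
\end{lemma}

\begin{proof}
Assume $m<n$, and write $\gamma_0,\gamma_1,\ldots$ for the basis in
Lemma~\ref{lemma-P}. Let $\mathfrak g\subseteq\Sym^2P_{m,n}$ be the Lie algebra
of the closure. If the image contains a nontrivial transvection along $x$, then
$x^2\in\mathfrak g$. So $J^2$ and the $\sigma_i$ show that every $\gamma_i^2$
lies in $\mathfrak g$. Up to a nonzero constant, $[x^2,y^2]$ is
$\pair xy\,xy$. Hence $\gamma_i\gamma_{i+1}\in\mathfrak g$, except perhaps when
$i=0$ and $m$ is even.

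In that case $\gamma_1=v_{m+2}-v_m$, with $v_{m+2}\in P_{m+1}^\perp$ and
$v_m\in P_{m+1}$. So $J\gamma_1=\gamma_1+2\gamma_0$, and the element
$J\sigma_{m+1}J^{-1}$ shows that $(\gamma_1+2\gamma_0)^2\in\mathfrak g$. Thus
$\gamma_0\gamma_1\in\mathfrak g$ as well.

Finally, for $i<j$ the bracket $[\gamma_i\gamma_j,\gamma_{j+1}^2]$ is a nonzero
multiple of $\gamma_i\gamma_{j+1}$. So $\mathfrak g=\Sym^2P_{m,n}$, and the
result follows since $G_{m,n}$ is connected.
\end{proof}

\section{The chain complex $\cD(\Gamma,n)$}\label{section-complex}

Here we define Hepworth's complex in a setting that includes both the groups and
the algebras of the last section.

\begin{definition}[Towers]
A \emph{tower} starting at $a\geqslant1$ is a sequence of augmented algebras
$\Gamma_a\to\Gamma_{a+1}\to\cdots$ together with compatible factorisations
\[
  \bbC C_{a,n}\longrightarrow\Gamma_n\longrightarrow A_n
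\]
of the natural maps of augmented algebras. We require that the images of
$C_{m,n}$ and $\Gamma_m$ in $\Gamma_n$ commute for $a\leqslant m\leqslant n$.
\end{definition}

\begin{example}
The group algebras $\bbC B_\bullet$ and $\bbC\Mod(\Sigma_\bullet)$ are towers
starting at $1$. For each $a$, both $\bbC C_{a,\bullet}$ and $A_{a,\bullet}$ are
towers starting at $a$.
\end{example}

\begin{definition}[The complex $\cD(\Gamma,n)$]\label{definition-D}
Let $\Gamma$ be a tower starting at $a$, and let $n\geqslant a$. Define a complex
of left $\Gamma_n$-modules, concentrated in degrees $0\leqslant p\leqslant n-a$,
by
\[
  \cD(\Gamma,n)_p=\Gamma_n\otimes_{\Gamma_{n-p}}\one,\qquad
  \partial(x\otimes1)=\sum_{j=0}^{p-1}(-1)^j\,x\tau_{p,j}\otimes1,
\]
where $\tau_{p,j}=\sigma_{n-p+j}\cdots\sigma_{n-p+1}$ and $\tau_{p,0}=1$.
\end{definition}

This is the complex of \cite[section~6]{Hepworth}, with degrees raised by one.
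The differential is well defined because $\tau_{p,j}\in C_{n-p,n}$. It squares
to zero because the braid relations give
$\tau_{p,j}\tau_{p-1,i}=\tau_{p,i}\tau_{p-1,j-1}\sigma_{n-p+1}$ for $i<j$.

Unlike an Iwahori-Hecke algebra, $A_{a,n}$ need not be flat over $A_{a,n-p}$. We
therefore include a condition on higher $\Tor$ groups in our notion of
acyclicity.

\begin{definition}
A tower $\Gamma$ is \emph{$c$-acyclic at $n$} if $\cD(\Gamma,n)$ is
$c$-connective and $\Tor_j^{\Gamma_{n-p}}(\Gamma_n,\one)=0$ whenever $j>0$ and
$p+j<c$.
\end{definition}

For our three towers of groups the second condition is automatic, and the first
is known.

\begin{proposition}\label{proposition-arcs}
\leavevmode
\begin{enumerate}
\item $\bbC B_\bullet$ is $(n-1)$-acyclic at $n$.
\item $\bbC C_{a,\bullet}$ is $\epsilon(a,n)$-acyclic at $n$, for $n>a$.
\item $\bbC\Mod(\Sigma_\bullet)$ is $\lfloor(n+1)/3\rfloor$-acyclic at $n$.
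\end{enumerate}
\end{proposition}

\begin{proof}
Take a connected surface with $r$ interior marked points and a basepoint on its
boundary. The complex of systems of disjoint arcs from the basepoint to distinct
marked points is $(r-2)$-connected \cite[Proposition~7.2]{HW}. The surface braid
group acts transitively on systems of $p$ arcs, with stabiliser the braid group
on $r-p$ strands, and the faces are as in Definition~\ref{definition-D}; see
\cite[section~5.6]{RWW}. For the disc, discarding the systems of $n$ arcs
gives~(1).

For the annulus we have
$C_{a,n}/C_{a,n-p}=\widetilde C_{a,n}/\widetilde C_{a,n-p}$ when $p<n-a$. So the
complex in (2) is $(n-a-1)$-connective. It is also exact in degree $0$, and
$\max(1,n-a-1)\geqslant\epsilon(a,n)$.

Harr, Vistrup and Wahl \cite[sections~2 and~4]{HVW} identify the semi-simplicial
set of cosets $\Mod(\Sigma_n)/\Mod(\Sigma_{n-p})$ with the disordered arc complex
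of $\Sigma_n$, whose arcs join the two lifts of the basepoint. They prove that
this complex is $\frac{2g+\nu-5}{3}$-connected, where $g$ is the genus and $\nu$
is the number of boundary components containing the two points. Here
$2g+\nu=n$. So our complex is exact in degrees $p\leqslant(n-2)/3$, which
is~(3).
\end{proof}

The following is the central result of the paper. Its proof occupies the next
two sections.

\begin{theorem}\label{theorem-acyclic}
If $\delta(a,n)\geqslant2$, then $A_{a,\bullet}$ is $(\delta(a,n)+1)$-acyclic at
$n$.
\end{theorem}

\section{$\cD(A_{a,\bullet},n)$ via varieties of frames}\label{section-frames}

In this section and the next we fix $a<n$ with
$\delta=\delta(a,n)\geqslant2$, and we write $P=P_{a,n}$. Our aim in this section
is to identify $\cD(A_{a,\bullet},n)$ with the dual of a complex of polynomial
functions.

For $1\leqslant k\leqslant n$ put $e_k=\alpha_k+\cdots+\alpha_n$. Then
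$\pair{e_i}{e_k}=1$ for $i<k$. For $i<n$ the element $\sigma_i$ sends $e_{i+1}$
to $e_i$, and it fixes $e_k$ when $k\neq i,i+1$. The vectors
$e_{a+1},\ldots,e_n$ all lie in the affine space $\bbA=e_n+P$.

\begin{definition}[The schemes $X_p$]
Let $X_p\subseteq\bbA^p$ be the closed subscheme defined by
$\pair{x_i}{x_j}=1$ for $i<j$. Let $X_p^\circ$ be the open subscheme where the
functionals $\pair{-}{x_i}$ are linearly independent on $P$. Deleting entries
makes $X_\bullet$ into an augmented semi-simplicial scheme, and so makes
$\cO(X_\bullet)$ into a cochain complex.
\end{definition}

\begin{lemma}\label{lemma-frames}
Let $p\leqslant\delta+1$.
\begin{enumerate}
\item $X_p^\circ\cong G_{a,n}/G_{a,n-p}$, with basepoint
$(e_{n-p+1},\ldots,e_n)$.
\item $X_p$ is smooth, and the complement of $X_p^\circ$ has codimension at least
$\max(2,2\delta-p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $n-a\geqslant2\delta-1$, and $n-a\geqslant2\delta$ if $a$ is even. So
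$n-p\geqslant a$, with equality only if $a$ is odd. The common kernel on $P$ of
the functionals $\pair{-}{e_k}$ for $k>n-p$ is therefore
$P\cap P_{n-p}=P_{a,n-p}$, which has codimension $p$. This shows that the
basepoint lies in $X_p^\circ$ and has stabiliser $G_{a,n-p}$.

Given $x\in X_p^\circ$, the identity of $P^\perp$ extends to an injective isometry
sending each $e_{n-p+i}$ to $x_i$. By Witt's theorem this extends to an element
of $G(P)$, so $X_p^\circ$ is a single orbit. The defining equations have
independent differentials along $X_p^\circ$, so it is smooth. This proves~(1).

Suppose that $n-p$ is odd. We claim that $X_p=X_p^\circ$. If not, then there is
$x\in X_p$ with a nontrivial combination $y=\sum c_ix_i$ in $P^\perp$. Pairing
with $x_i-x_{i+1}\in P$ gives $c_i+c_{i+1}=0$, so we may take
$y=x_1-x_2+\cdots\pm x_p$. If $p$ is odd then $y\in\bbA$ and $n$ is even, so that
$v_n\in P$ and $\pair{v_n}{y}=1$. This is a contradiction. If $p$ is even then
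$y$ lies in the radical of $P$, and $\pair{y}{e_n}=\pair{y}{x_1}=1$. But $n$ is
odd, so the radical is orthogonal to $e_n$ by Lemma~\ref{lemma-P}. This proves
the claim.

Now suppose that $n-p$ is even and $p\geqslant1$. Forgetting $x_1$ is an
equivariant map to the homogeneous space $X_{p-1}$, whose fibre over the
basepoint is the affine space $e_{n-p+1}+P_{a,n-p+1}$. So $X_p$ is smooth. A
point of this fibre lies outside $X_p^\circ$ exactly when it is orthogonal to
$P_{a,n-p+1}$. If such points exist, their codimension is the rank of the form on
$P_{a,n-p+1}$. By Lemma~\ref{lemma-P} this is $2\delta-2\lfloor p/2\rfloor$,
which is even and at least $2\delta-p\geqslant1$.
\end{proof}

\begin{proposition}\label{proposition-frames}
In degrees $p\leqslant\delta+1$ the complex $\cD(A_{a,\bullet},n)$ is the linear
dual of $\cO(X_\bullet)$. Moreover $\Tor_j^{A_{a,n-p}}(A_{a,n},\one)=0$ whenever
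$j>0$ and $p+j\leqslant\delta$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lemma-tor} and~\ref{lemma-frames}, the $j$-th $\Tor$ group is dual
to $H^j(X_p^\circ,\cO)$. By Lemma~\ref{lemma-depth} the latter is $\cO(X_p)$ for
$j=0$, and is zero for $0<j\leqslant2\delta-p-2$. This range includes
$0<j\leqslant\delta-p$. The differentials agree because $\tau_{p,j}$ carries
$(e_{n-p+2},\ldots,e_n)$ to the tuple obtained from $(e_{n-p+1},\ldots,e_n)$ by
deleting $e_{n-p+1+j}$.
\end{proof}

\section{The filtration by polynomial degree}\label{section-filtration}

To prove Theorem~\ref{theorem-acyclic} it remains to show that $\cO(X_\bullet)$
is exact in degrees $p\leqslant\delta$. The argument depends on the parity of
$n$.

\subsection{An odd number of strands}

\begin{proposition}\label{proposition-odd}
If $n$ is odd, then $\cO(X_\bullet)$ is exact in degrees $p\leqslant\delta$.
\end{proposition}

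\begin{proof}
The radical of $P$ is orthogonal to $e_n$, so $\bbA$ contains a point of
$P^\perp$. Taking this point as origin identifies $X_p$ with $Y_p(P)$,
compatibly with deleting entries. The form on $P$ has rank $2\delta$, so
Lemma~\ref{lemma-null} gives $\gr\cO(X_p)=\cO(N_p(P))$ for
$p\leqslant\delta+1$. Now $N_\bullet(P)$ is a cone, since the maps
\[
  (x_1,\ldots,x_p)\longmapsto(0,x_1,\ldots,x_p)
\]
induce a contracting homotopy of $\cO(N_\bullet(P))$. So a cocycle in $\cO(X_p)$
with $p\leqslant\delta$ is cohomologous to one of lower polynomial degree, and by
induction it is a coboundary.
\end{proof}

\subsection{An even number of strands}

Now let $n$ be even. Then $P=P'\oplus\bbC v_n$, where $P'=P_{a,n-1}$ is
orthogonal to $e_n$, and the form on $P'$ has rank $2h$ with $h=\delta-1$.
Writing points of $\bbA$ as $x=e_n+w+tv_n$ with $w\in P'$, we have
\[
  \pair{x}{x'}=\pair{w}{w'}+t-t'.
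\]
This pairing is preserved by the affine maps
\[
  (w,t)\longmapsto(w+w_0,\;t+t_0+\pair{w_0}{w}).
\]
They form a unipotent group $U$ that acts simply transitively on $\bbA$.

Put $K^j=\cO(X_{j+1})$ for $j\geqslant0$, and write points of $X_{j+1}$ as
$(x_0,\ldots,x_j)$. Let $\Omega^\bullet$ be the algebraic de Rham complex of
$\bbA$. By Stokes' theorem, integration over the affine simplex with vertices
$x_0,\ldots,x_j$ is a $U$-equivariant chain map
\[
  I\colon\Omega^\bullet\longrightarrow K^\bullet .
\]
We begin by describing the $U$-invariants on each side.

Put $\Lambda^j=\bigwedge^j(P')^*$, and let $\omega\in\Lambda^2$ be the
alternating form. Let $\vartheta$ be the $1$-form with
$\vartheta_x(y)=\pair yx$ for $x\in\bbA$ and $y\in P$. It is invariant, and
\[
  (\Omega^j)^U=\Lambda^j\oplus\vartheta\wedge\Lambda^{j-1},\qquad
  d(\xi+\vartheta\wedge\eta)=-2\,\omega\wedge\eta .
\]

On the other side, the first vertex and the differences $u_i=w_i-w_0$ identify
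$X_{j+1}$ with $\bbA\times Y_j(P')$. So $(K^j)^U=\cO(Y_j(P'))$, and the face maps
are linear in the $u_i$. For $\xi\in\Lambda^j$ and $\eta\in\Lambda^{j-1}$ we have
\begin{align}
  I(\xi)&=\frac1{j!}\,\xi(u_1,\ldots,u_j),\label{equation-xi}\\
  I(\vartheta\wedge\eta)&=\frac{2}{(j+1)!}\sum_{i=1}^j(-1)^i\,i\,
  \eta(u_1,\ldots,\widehat{u_i},\ldots,u_j).\label{equation-eta}
\end{align}
To obtain the second formula, note that the coefficients of $\vartheta$ are
affine, so that we may evaluate them at the barycentre $b$. The equations of
$X_{j+1}$ give $\vartheta_b(x_i-x_0)=\pair{x_i-x_0}{b}=-2i/(j+1)$.

Let $L_j$ be the kernel of the sum map $\bbC^{j+1}\to\bbC$. By
Lemma~\ref{lemma-null},
\begin{equation}\label{equation-graded}
  \gr\,(K^j)^U=\bigoplus_\lambda V_\lambda(P')^*\otimes\bS_\lambda(L_j)
  \qquad\text{for }j\leqslant h+1,
\end{equation}
where the $\lambda$ summand has polynomial degree $|\lambda|$. Note that
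$V_{(1^k)}(P')^*=\Lambda^k/\omega\Lambda^{k-2}$.

\begin{lemma}\label{lemma-graded}
The complex~\eqref{equation-graded} has the following properties.
\begin{enumerate}
\item For $j\leqslant h$, every $j$-cocycle is the sum of a coboundary and a
function $\xi(u_1,\ldots,u_j)$ with $\xi\in\Lambda^j$.
\item For $1\leqslant j\leqslant h+1$, the summands $\lambda=(1^j)$ and
$\lambda=(1^{j-1})$ contain no nonzero $j$-coboundaries.
\end{enumerate}
\end{lemma}

\begin{proof}
The cosimplicial vector space $j\mapsto\bbC^{j+1}$ is acyclic, so the cohomology
of $L_\bullet$ is one-dimensional and lies in degree $1$. By the Eilenberg-Zilber
theorem, the cohomology of $L_\bullet^{\otimes k}$ is the sign representation in
degree $k$. Hence $\bS_\lambda(L_\bullet)$ is acyclic unless $\lambda=(1^k)$. The
complex $\bigwedge^kL_\bullet$ is zero below degree $k$ and one-dimensional in
degree $k$, and that term is its whole cohomology. Both claims follow.
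\end{proof}

\begin{lemma}\label{lemma-invariants}
The map $I\colon H^j((\Omega^\bullet)^U)\to H^j((K^\bullet)^U)$ is surjective for
$j\leqslant h$ and injective for $j\leqslant h+1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma-graded}(1) and~\eqref{equation-xi}, we can lower the
polynomial degree of a $j$-cocycle with $j\leqslant h$ by subtracting a
coboundary and some $I(\xi)$. This proves surjectivity.

Injectivity is clear for $j=0$, so let $1\leqslant j\leqslant h+1$. Suppose that
$z\in(K^j)^U$ is the coboundary of an invariant cochain $\gamma$, and that $z$
has polynomial degree at most $k$, where $k\geqslant j-1$. If $\gamma$ has degree
greater than $k$, then its leading term is a cocycle. This is a coboundary by
Lemma~\ref{lemma-graded}(1), so it can be removed. We may thus assume that
$\gamma$ has degree at most $k$. In particular the image of $z$ in $\gr_k$ is a
coboundary.

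Now let $\xi+\vartheta\wedge\eta$ be a closed invariant $j$-form whose integral
is a coboundary. Apply the last paragraph with $k=j$. By
Lemma~\ref{lemma-graded}(2) we get $\xi\in\omega\Lambda^{j-2}$. Then $\xi$ is the
derivative of an invariant form, so we may assume that $\xi=0$. Next apply it
with $k=j-1$. The function~\eqref{equation-eta} is the tensor product of the
class of $\eta$ with a nonzero vector of $\bigwedge^{j-1}L_j$. So
Lemma~\ref{lemma-graded}(2) gives $\eta=\omega\wedge\eta'$ with
$\eta'\in\Lambda^{j-3}$. Our form is closed, so $\omega^2\wedge\eta'=0$. Since
$\omega$ has rank $2h$, multiplication by $\omega^2$ is injective in degrees at
most $h-2$. Hence $\eta'=0$, and so $\eta=0$.
\end{proof}

\begin{proposition}\label{proposition-even}
If $n$ is even, then $\cO(X_\bullet)$ is exact in degrees $p\leqslant\delta$.
\end{proposition}

\begin{proof}
Let $Z$ be the mapping cone of $I$, with $Z^j=\Omega^{j+1}\oplus K^j$.
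Lemma~\ref{lemma-invariants} says that $H^j(Z^U)=0$ for $j\leqslant h$. Each
$Z^j$ is a sum of copies of $\cO(U)$, and so is an injective rational
$U$-module. There is therefore a spectral sequence
$H^i(U,H^j(Z))\Rightarrow H^{i+j}(Z^U)$. If $j$ is least with $H^j(Z)\neq0$, then
$H^j(Z^U)=H^j(Z)^U$, and this is nonzero because $U$ is unipotent. So $H^j(Z)=0$
for $j\leqslant h$.

By the Poincar\'e lemma it follows that $H^0(K^\bullet)$ consists of the
constants, and that $H^j(K^\bullet)=0$ for $0<j\leqslant h$. This is the required
exactness in degrees $p\leqslant h+1=\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem-acyclic}]
Combine Propositions~\ref{proposition-frames}, \ref{proposition-odd}
and~\ref{proposition-even}.
\end{proof}

\section{Obtaining the spectral sequence}\label{section-ss}

We will compare different towers by regarding them as modules over a single dg
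category. In this section we construct the category, and we show that the
acyclicity of a tower controls the corresponding module. For groups, arguments
of this kind appear in~\cite{EVW,Krannich,RW}.

For an augmented algebra $R$, let $\BAR(R)$ be the normalised bar resolution of
$\one$ by free left $R$-modules. Two homomorphisms $R,R'\to R''$ with commuting
images give a shuffle product
$*\colon\BAR(R)\otimes\BAR(R')\to\BAR(R'')$. These products are associative,
unital and natural.

\begin{definition}[The category $\cC$ and the modules $M_\Gamma$]
Let $\cC$ be the dg category with objects $1,2,\ldots$, in which the complex of
maps from $m$ to $n$ is
\[
  \cC(m,n)=A_n\otimes_{\bbC C_{m,n}}\BAR(\bbC C_{m,n})
\]
for $m\leqslant n$, and is zero otherwise. Composition is given by
\begin{equation}\label{equation-composition}
  (x\otimes u)(y\otimes u')=xy\otimes(u*u').
\end{equation}
For a tower $\Gamma$ starting at $a$, put
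$M_\Gamma(n)=A_n\otimes_{\Gamma_n}\BAR(\Gamma_n)$ for $n\geqslant a$, and
$M_\Gamma(n)=0$ for $n<a$. The same formula makes $M_\Gamma$ into a left (that
is, covariant) $\cC$-module.
\end{definition}

Formula~\eqref{equation-composition} is well defined because $C_{m,n}$ commutes
with $A_m$. Observe that $\cC(n,n)=A_n$. We write $\Lt_\cC$ for the derived
tensor product, computed by the two-sided bar construction. Since $\cC$ is
non-negatively graded, the tensor product of an objectwise $c$-connective module
and an objectwise $c'$-connective module is $(c+c')$-connective.

\begin{definition}[The modules $\cW_n$]
For $m\leqslant n$ put
\[
  \cW_n(m)=A_n\otimes_{\bbC C_{m,n}}
  \big(\cD(\bbC C_{m,\bullet},n)\otimes\BAR(\bbC C_{m,n})\big),
\]
using the diagonal action, and put $\cW_n(m)=0$ for $m>n$. We make $\cW_n$ into a
right $\cC$-module by letting $y\otimes u'\in\cC(m',m)$ send
$x\otimes z\otimes u$ to $xy\otimes z'\otimes(u*u')$, where $z'$ is the image of
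$z$ in $\cD(\bbC C_{m',\bullet},n)$.
\end{definition}

This is well defined because $C_{m',m}$ fixes $z'$. Indeed, that group commutes
with $C_{m,n}$, and it lies in $C_{m',n-p}$ for $p\leqslant n-m$. We have
$\cW_n(n)=A_n$, and Proposition~\ref{proposition-arcs}(2) shows that
\begin{equation}\label{equation-W}
  \cW_n(m)\text{ is $\epsilon(m,n)$-connective for }m<n.
\end{equation}

\begin{proposition}\label{proposition-ss}
If a tower $\Gamma$ is $c$-acyclic at $n$, then $\cW_n\Lt_\cC M_\Gamma$ is
$c$-connective.
\end{proposition}

\begin{proof}
Filter $\cW_n$ by the degree $p$ in $\cD$. After shifting down by $p$, the $p$-th
quotient takes the value $A_n\otimes_{\bbC C_{m,n-p}}\BAR(\bbC C_{m,n})$ at
$m\leqslant n-p$, and is zero elsewhere. The inclusions of bar resolutions give a
quasi-isomorphism to it from $A_n\otimes_{A_{n-p}}\cC(-,n-p)$. So the
corresponding quotient of $\cW_n\Lt_\cC M_\Gamma$ is
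\[
  A_n\Lt_{A_{n-p}}M_\Gamma(n-p)\simeq A_n\Lt_{\Gamma_{n-p}}\one
\]
for $p\leqslant n-a$, and is zero for larger $p$.

Now repeat the definitions of $\cC$, $\cW_n$ and $M_\Gamma$ on the objects
$k\geqslant a$, with $\Gamma_k$ in place of $A_k$. Call the results $\cC'$,
$\cW_n'$ and $M'$, and put $T=\cW'_n\Lt_{\cC'}M'$. The same filtration gives a
spectral sequence
\[
  E^1_{p,j}=\Tor_j^{\Gamma_{n-p}}(\Gamma_n,\one)\Longrightarrow H_{p+j}(T).
\]
Its differential $d^1$ is induced by $\partial$, so the row $j=0$ is
$\cD(\Gamma,n)$. The hypothesis therefore shows that $T$ is $c$-connective. The
natural filtered map $A_n\Lt_{\Gamma_n}T\to\cW_n\Lt_\cC M_\Gamma$ is a
quasi-isomorphism on each filtration quotient, and the result follows.
\end{proof}

\begin{definition}
A function $c\colon\{1,2,\ldots\}\to\mathbb{Z}_{\geqslant0}$ is \emph{slow} if
$c(n)-c(m)\leqslant\epsilon(m,n)$ for all $m<n$. A left $\cC$-module $M$ is
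\emph{$c$-bounded} if $\cW_n\Lt_\cC M$ is $c(n)$-connective for all $n$.
\end{definition}

\begin{lemma}\label{lemma-cells}
Let $c$ be slow and let $M$ be $c$-bounded. Let $Y$ be a right $\cC$-module that
vanishes on all large objects. If $Y(m)$ is $(e-c(m))$-connective for all $m$,
then $Y\Lt_\cC M$ is $e$-connective.
\end{lemma}

\begin{proof}
Regard $A_m$ as a right $\cC$-module concentrated on the object $m$, and put
$Q_m=A_m\Lt_\cC M$. The part of $Y$ on the objects at most $m$ is a submodule.
This gives a finite filtration of $Y\Lt_\cC M$ with quotients
$Y(m)\Lt_{A_m}Q_m$. So it is enough to show that each $Q_n$ is
$c(n)$-connective, which we do by induction on $n$.

Apply the filtration to $\cW_n\Lt_\cC M$. The top quotient is $Q_n$. By
\eqref{equation-W} and induction, the quotient for $m<n$ is
$(\epsilon(m,n)+c(m))$-connective, and so is $c(n)$-connective. The whole complex
is $c(n)$-connective by assumption, and hence so is $Q_n$.
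\end{proof}

\section{The comparison theorem}\label{section-comparison}

We can now transfer stability from the algebraic groups $G_{m,n}$ to any
sufficiently acyclic tower of groups.

\begin{theorem}\label{theorem-comparison}
Let $\Gamma_\bullet$ be a sequence of groups whose group algebras form a tower
starting at $1$. Let $c$ be slow, and suppose that the tower is $c(k)$-acyclic at
$k$ for every $k$. Let $n<n'$, and let $V\to V'$ be an equivariant map between
finite-dimensional rational representations of $G_n$ and $G_{n'}$. Suppose that
whenever $j\geqslant0$ and $c(m)+j\leqslant d$ we have $m\leqslant n$ and
\[
  H_j(G_{m,n'},G_{m,n};V',V)=0.
\]
Then $H_d(\Gamma_{n'},\Gamma_n;V',V)=0$.
\end{theorem}

For the proof, define a dg category $\cA$ in the same way as $\cC$, but with
\[
  \cA(m,n)=A_n\otimes_{A_{m,n}}\BAR(A_{m,n}).
\]
There is a dg functor $\cC\to\cA$, and the left $\cC$-module $\cA(a,-)$ is the
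one associated to the tower $A_{a,\bullet}$. Let $\cI$ be the homotopy fibre of
the map of $\cC$-bimodules $\cC\to\cA$.

\begin{lemma}\label{lemma-I}
\leavevmode
\begin{enumerate}
\item Every $\cI(m,n)$ is $1$-connective, and it is acyclic if $m\geqslant n$.
\item If $c$ is slow and $M$ is $c$-bounded, then $\cI\Lt_\cC M$ is $c$-bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
The case $m\geqslant n$ of (1) is clear. For $m<n$, choose finitely many
generators $g_1,\ldots,g_k$ of $C_{m,n}$. By Lemma~\ref{lemma-dense} the sequence
\[
  0\longrightarrow\bbC\longrightarrow\cO(G_{m,n})
  \xrightarrow{\ (g_i-1)\ }\cO(G_{m,n})^{\oplus k}
\]
is exact. Dualising gives $A_{m,n}\otimes_{\bbC C_{m,n}}\one=\one$. So the fibre
of $A_{m,n}\Lt_{\bbC C_{m,n}}\one\to\one$ is $1$-connective. Applying
$A_n\Lt_{A_{m,n}}-$ to this fibre gives $\cI(m,n)$, which proves~(1).

For (2), fix $n$ and put $Y=\cW_n\Lt_\cC\cI$. By (1), $Y(m)$ is always
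$1$-connective, and it is acyclic for $m\geqslant n$. For $m<n$ it is the fibre
of
\[
  \cW_n(m)\longrightarrow\cW_n\Lt_\cC\cA(m,-).
\]
The source is $\delta(m,n)$-connective by~\eqref{equation-W}. If
$\delta(m,n)\geqslant2$, then the target is $(\delta(m,n)+1)$-connective by
Theorem~\ref{theorem-acyclic} and Proposition~\ref{proposition-ss}. So in every
case $Y(m)$ is $\epsilon(m,n)$-connective. Since $c$ is slow,
Lemma~\ref{lemma-cells} shows that $Y\Lt_\cC M$ is $c(n)$-connective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem-comparison}]
Put $M_0=M_{\bbC\Gamma}$ and $M_{i+1}=\cI\Lt_\cC M_i$. There are exact triangles
\[
  M_{i+1}\longrightarrow M_i\longrightarrow\cA\Lt_\cC M_i.
\]
By Proposition~\ref{proposition-ss} and Lemma~\ref{lemma-I}, each $M_i$ is
$c$-bounded and objectwise $i$-connective.

Let $Y$ be the mapping cone of the natural map of right modules
\[
  V\otimes_{A_n}\cC(-,n)\longrightarrow V'\otimes_{A_{n'}}\cC(-,n').
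\]
The homology of $Y\Lt_\cC M_0$ is $H_*(\Gamma_{n'},\Gamma_n;V',V)$. Similarly, for
$m\leqslant n$ the homology of $(Y\Lt_\cC\cA)(m)$ is
$H_*(G_{m,n'},G_{m,n};V',V)$. The hypothesis thus says that
$(Y\Lt_\cC\cA)(m)$ is $(d+1-c(m))$-connective when $c(m)\leqslant d$, and this is
automatic when $c(m)>d$.

By Lemma~\ref{lemma-cells}, each $Y\Lt_\cC\cA\Lt_\cC M_i$ is $(d+1)$-connective.
So is $Y\Lt_\cC M_{d+1}$. The triangles now show, by downward induction on $i$,
that $Y\Lt_\cC M_0$ is $(d+1)$-connective.
\end{proof}

\section{The homology of the groups $G_{m,n}$}\label{section-rational}

It remains to compute the groups in the hypothesis of
Theorem~\ref{theorem-comparison}. Since $G(P)$ acts trivially on $F/P$, there is
a natural map
\[
  \pi\colon H_0(G(P);V_\lambda(F))\longrightarrow\bS_\lambda(F/P).
\]
We will show that in a range it accounts for all of the homology.

\begin{lemma}\label{lemma-symplectic}
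Let $F$ be symplectic, and let $P\subseteq F$ have dimension $k$ and radical of
dimension $\rho\leqslant2$.
\begin{enumerate}
\item $H_j(G(P);V_\lambda(F))=0$ for $0<j\leqslant k-\rho$.
\item $\pi$ is an isomorphism if $l(\lambda)\leqslant k+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $V=V_\lambda(F)$ and $W=P^\perp$. Let $X\subseteq\Hom(W,F)$ be the affine
scheme of maps that preserve the forms. The injective maps make up a smooth open
subscheme $X^\circ$, which is $\Sp(F)/G(P)$ by Witt's theorem.

Choose a complement $W_0$ to the radical of $W$. Restriction to $W_0$ makes $X$ a
homogeneous bundle over $\Sp(F)/\Sp(W_0^\perp)$ with fibre $N_\rho(W_0^\perp)$,
where $\dim W_0^\perp=k+\rho$. The fibre is an affine space or a hypersurface, so
$X$ is Cohen-Macaulay. If $\rho=0$ then $X=X^\circ$. Otherwise the linearly
dependent tuples have codimension $k+1$ in the fibre when $\rho=1$, and
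codimension $k$ when $\rho=2$. By Lemma~\ref{lemma-depth},
$\cO(X^\circ)=\cO(X)$, and $H^j(X^\circ,\cO)=0$ for $0<j\leqslant k-\rho$. Since
$\Sp(F)$ is reductive, Shapiro's lemma gives
\[
  H^j(G(P),V^*)=\big(V^*\otimes H^j(X^\circ,\cO)\big)^{\Sp(F)},
\]
and (1) follows.

Taking $j=0$, we see that an invariant functional on $V$ is the value, at the
inclusion of $W$, of an equivariant map $X\to V^*$. By reductivity this lifts to
an equivariant polynomial map $\Hom(W,F)\to(F^{\otimes|\lambda|})^*$. By the first
fundamental theorem for $\Sp(F)$, the lift is a polynomial in the pairings among
the images of vectors of $W$ and the tensor factors. A term that pairs two tensor
factors vanishes on $V$. So the functional factors through
$(W^*)^{\otimes|\lambda|}=(F/P)^{\otimes|\lambda|}$, and $\pi$ is injective.

For surjectivity, write $l=l(\lambda)$ and $\dim F=2g$. The case $l=0$ is clear.
If $l>g+1$ then $\dim F/P<l$, and the target is zero. Otherwise choose an
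isotropic subspace with basis $x_1,\ldots,x_{l-1}$ that meets $W$ trivially. A
general translate of any isotropic subspace of this dimension will do, because
$l-1\leqslant k$ and $\Sp(F)$ is transitive on $\mathbb{P}(F)$. The functionals
$\pair{x_i}{-}$ are then independent on $P$. So the map
\[
  F^l\longrightarrow(F/P)^l\times\bbC^{\binom l2},
\]
which records the classes of the entries and their pairings, is a submersion at
$(x_1,\ldots,x_{l-1},0)$. Hence $N_l(F)\to(F/P)^l$ is dominant, and pullback of
functions along it is injective. By Lemma~\ref{lemma-null}(1), the
$\bS_\lambda(\bbC^l)$-component of this pullback is the map
$\bS_\lambda(F/P)^*\to V^*$. So $\pi$ is surjective.
\end{proof}

The next lemma is needed only for Theorem~\ref{theorem-braid}(2).

\begin{lemma}\label{lemma-all-n}
Let $n$ have either parity, let $j\geqslant0$, and suppose that
$j+l(\lambda)+2\leqslant n-m$. Then $H_j(G_{m,n};V_\lambda(P_n))$ is zero if
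$j>0$, and maps isomorphically to $\bS_\lambda(P_n/P_{m,n})$ if $j=0$.
\end{lemma}

\begin{proof}
For odd $n$ this follows from Lemma~\ref{lemma-symplectic}, so let $n$ be even.
Write $P=P_{m,n}$, $k=n-m$ and $l=l(\lambda)$. If $l>n/2$ then $V_\lambda(P_n)$
and $\bS_\lambda(P_n/P)$ are both zero, so assume that $l\leqslant n/2$.

The form on $P_n$ has rank $n-2$. By Lemma~\ref{lemma-null}(2), both $N_l(P_n)$
and $N_l(P_{n+1})$ are complete intersections. So the $l$ linear equations that
cut out the first inside the second form a regular sequence. They are
$G(P)$-invariant, and we obtain an equivariant Koszul resolution of
$\cO(N_l(P_n))$ with terms
$\cO(N_l(P_{n+1}))\otimes\bigwedge^i\bbC^l$ for $0\leqslant i\leqslant l$.

Consider the resulting spectral sequence in rational cohomology, and apply
Lemma~\ref{lemma-symplectic} with $F=P_{n+1}$. The zeroth row is the Koszul
resolution of $\cO((P_n/P)^l)$ over $\cO((P_{n+1}/P)^l)$. Rows $1,\ldots,k-2$
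vanish, and the remaining rows lie in total degrees at least $k-1-l$. So in
degrees at most $k-2-l$ the cohomology of $\cO(N_l(P_n))$ is $\cO((P_n/P)^l)$,
concentrated in degree $0$. Now take the $\bS_\lambda(\bbC^l)$-component and
dualise.
\end{proof}

Finally, we record that the natural map
\begin{equation}\label{equation-quotient}
  P_n/P_{m,n}\longrightarrow P_{n'}/P_{m,n'}
\end{equation}
is an isomorphism for $m<n<n'$, and also for $m=n$ when $n$ is odd. In these
cases both sides have dimension $m-1$, and $P_n\cap P_{m,n'}=P_{m,n}$.

\section{Proof of Theorems~\ref{theorem-mcg} and~\ref{theorem-braid}}
\label{section-proof}

For the braid groups put $s=2$ and $c(m)=\lfloor m/2\rfloor$. For the mapping
class groups put $s=3$ and $c(m)=\lfloor(m+1)/3\rfloor$. The first function is
slow by definition. The second is slow because
$\lceil k/3\rceil\leqslant\max(1,\lfloor k/2\rfloor)$ for all $k\geqslant1$. By
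Proposition~\ref{proposition-arcs} each tower is $c(m)$-acyclic at $m$, so
Theorem~\ref{theorem-comparison} applies. In both cases
\begin{equation}\label{equation-m}
  c(m)+j\leqslant d\quad\text{implies}\quad m\leqslant s(d-j)+1 .
\end{equation}

We prove Theorem~\ref{theorem-mcg} and Theorem~\ref{theorem-braid}(1) together.
Take $n=2g-1$ and $n'=2g+1$, with $V=V_\lambda(P_n)$ and $V'=V_\lambda(P_{n'})$,
and assume that $sd<2g-\max(1,l(\lambda))$. If $j\geqslant0$ and
$c(m)+j\leqslant d$, then~\eqref{equation-m} gives
\[
  n-m\geqslant\max(1,l(\lambda))-1+sj.
\]
In particular $m\leqslant n$, $l(\lambda)\leqslant n-m+1$, and
$j\leqslant n-m-1$ if $j>0$. The radicals of $P_{m,n}$ and $P_{m,n'}$ have
dimension at most $1$. So Lemma~\ref{lemma-symplectic} and
\eqref{equation-quotient} show that
\[
  H_i(G_{m,n};V)\longrightarrow H_i(G_{m,n'};V')
\]
is an isomorphism for $i=0$, and that both sides vanish for $0<i\leqslant j$. The
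relative group in degree $j$ therefore vanishes, and
Theorem~\ref{theorem-comparison} gives the result.

For Theorem~\ref{theorem-braid}(2), compare $n-1$ with $n$, and assume that
$2d\leqslant n-l(\lambda)-4$. If $j\geqslant0$ and $c(m)+j\leqslant d$, then
\eqref{equation-m} gives $j+l(\lambda)+2\leqslant(n-1)-m$. The same argument now
applies, using Lemma~\ref{lemma-all-n} in place of
Lemma~\ref{lemma-symplectic}.

The uniform ranges follow because both coefficient modules vanish when
$l(\lambda)>g$ in the first two statements, and when $l(\lambda)>n/2$ in the
third. \qed

\end{document}
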